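\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\setenumerate{label=(\roman*)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Slowly growing averaging sequences for amenable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every countably infinite amenable group can be enumerated so that the initial segments form a F\o lner sequence along which the pointwise ergodic theorem holds in $L\log L$. It holds in $L^1$, unless the group is a torsion group whose finite subgroups have bounded order; we know of no infinite amenable group of this kind. Outside that class, and in particular for the lamplighter group, this answers Lindenstrauss's question on F\o lner sequences of exponential growth that satisfy the $L^1$ pointwise ergodic theorem. The proof uses a maximal inequality for blocks of scales; adapting the effective Vitali covering argument of Kalikow--Weiss and Gabor to these blocks also gives an upcrossing inequality. We also show that the standard F\o lner boxes of the lamplighter group fail the pointwise ergodic theorem in $L^1$, while slightly trimmed boxes satisfy it.
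\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite amenable group. By a m.p.s.\ we mean a measure preserving action of $G$ on a probability space $(X,\mathscr{B},\mu)$, and we denote its invariant $\sigma$-algebra by $\mathscr{I}$. For a finite nonempty $F\subset G$ put
\[
\A_F f(x)=\frac1{|F|}\sum_{g\in F}f(gx).
\]
Call a sequence $(F_n)$ \textit{good for $L^1$} if $\A_{F_n}f\to\mathbb{E}(f|\mathscr{I})$ a.e., for every m.p.s.\ and every integrable $f$. Call it \textit{good for $L\log L$} if this holds whenever $|f|\log(e+|f|)$ is integrable. Lindenstrauss \cite{Lin} proved the following:

\begin{thm}\label{thm:lin}
A left F\o lner sequence $(F_n)$ is good for $L^1$ if it is tempered, that is, if $\sup_n\big|\bigcup_{i<n}F_i^{-1}F_n\big|/|F_n|<\infty$.
\end{thm}

Tempered sequences always exist, but they may be forced to be very sparse. In the lamplighter group they must grow super-exponentially \cite{Lin}, and Hochman \cite{Hoc} showed the same for any amenable group containing $\Z^d$ for all $d$. The later results for general amenable groups in \cite{Gab,CW,CXZ} also use rapidly growing sequences. As Hochman points out, this means that the sample must be enlarged drastically before an estimate of the mean can be updated, whereas in $\Z$ every new observation can be used. The following question was raised in \cite{Lin}; we take it from Nevo's survey \cite[Section 6]{Nev}.

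\begin{question*}
Is there always a F\o lner sequence of exponential growth which is good for $L^1$?
\end{question*}

We consider countable groups only. We read exponential growth in the strict sense of (\ref{eq:growth}) below, so that repeating the terms of a tempered sequence is not a solution. Positive answers are classical for groups of polynomial growth (see \cite{Nev}). In the continuous setting, a weak type inequality for certain exponentially growing rectangles in the $ax+b$ group is due to Giulini and Sj\"ogren \cite{GS}.

Say that $G$ is \textit{exceptional} if it is a torsion group and the orders of its finite subgroups are bounded. An exceptional group has bounded exponent and is not locally finite. Hence it is neither elementary amenable \cite{Chou} nor residually finite \cite{Zel}. We know of no exceptional amenable group.

Given $\alpha<\beta$ and a real sequence, a \textit{pattern of length $N$} is a list of indices $n_1<\dots<n_{2N}$ such that the terms at $n_1,n_3,\dots$ are $\le\alpha$ (\textit{low}) and those at $n_2,n_4,\dots$ are $\ge\beta$ (\textit{high}). It consists of $N$ \textit{pairs} $(n_{2i-1},n_{2i})$. The \textit{number of upcrossings} of the sequence is the supremum of the lengths of its patterns. Our main result is the following.

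\begin{thm}\label{thm:main}
Every countably infinite amenable group $G$ has a left F\o lner sequence $(F_n)$ which is good for $L\log L$ and satisfies, for some constant $b$,
\begin{equation}\label{eq:growth}
2|F_n|\le|F_{n+1}|\le b|F_n|\quad(\forall n).
\end{equation}
If $G$ is not exceptional, then $(F_n)$ is good for $L^1$. Moreover, in that case, for any m.p.s., any integrable $f\ge0$ and any $0<\alpha<\beta$, the number $U(x)$ of upcrossings of $(\A_{F_n}f(x))_n$ satisfies
\[
\int U\,d\mu\le\kappa\|f\|_1,
\]
where $\kappa$ depends only on $\alpha$ and $\beta$.
\end{thm}

The sets $F_n$ are unions of many small F\o lner sets. This allows us to fill the gaps between them one element at a time, and to recover Birkhoff's theorem in its original form:

\begin{cor}\label{cor:enum}
Every countably infinite amenable group $G$ has an enumeration $g_1,g_2,\dots$, without repetitions, whose initial segments form a left F\o lner sequence, and such that in every m.p.s.
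\[
\frac1N\sum_{i=1}^N f(g_ix)\longrightarrow\mathbb{E}(f|\mathscr{I})(x)\quad\text{a.e.}
\]
for all $f\in L\log L$. If $G$ is not exceptional, this holds for all $f\in L^1$.
\end{cor}

Passing to subsequences, one gets good increasing F\o lner sequences with any prescribed increasing sequence of cardinalities.

The method for the upcrossing inequality comes from Gabor's proof \cite{Gab} of a fluctuation bound for amenable groups, which extends the effective Vitali covering of Kalikow and Weiss \cite{KW}. That proof selects sets from the largest scale to the smallest, avoiding a neighbourhood of the sets already selected, as in \cite{Lin,Wei}. It then alternates between sets of high and of low average, which forces volumes to change geometrically. We observe that a scale enters the selection only through a disjointification lemma, and that such a lemma holds for any family of sets that obeys a maximal inequality. So one scale can be replaced by an arbitrarily long \textit{block} of sets. Invariance is then required only between blocks, and the gaps of a tempered sequence can be bridged inside them. The resulting maximal inequality (Proposition \ref{prop:max}) is in the spirit of the localization theorem of Naor and Tao \cite{NT} for microdoubling metric spaces. The fluctuation bound of \cite{Gab} is exponential and ours is not, but ours allows unbounded functions and one-sided F\o lner sequences.

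In the lamplighter group one can give explicit sequences, and they show that some care is needed in $L^1$. This group is $\mathbb{L}=\big(\bigoplus_{\Z}\Z/2\Z\big)\rtimes\Z$, generated by commuting involutions $\sigma_i$ ($i\in\Z$) and an element $\tau$ with $\tau\sigma_i\tau^{-1}=\sigma_{i+1}$. For $0<\theta\le1$ let
\[
H_n=\langle\sigma_i:|i|\le n\rangle,\qquad B_n^\theta=\{\tau^ih:\ |i|\le\theta n,\ h\in H_n\}.
\]
Since $\sigma_0\tau^i=\tau^i\sigma_{-i}$, these sets form an increasing left F\o lner sequence, and $|B_{n+1}^\theta|/|B_n^\theta|\to4$. The standard boxes are those with $\theta=1$.

\begin{thm}\label{thm:lamp}
\begin{enumerate}
\item For $0<\theta<1$, the sequence $(B_n^\theta)$ is good for $L^1$.
\item There are a m.p.s.\ of $\mathbb{L}$ and an integrable $f\ge0$ such that $\sup_n\A_{B_n^1}f=\infty$ a.e.
\end{enumerate}
\end{thm}

We do not settle the $L^1$ problem for exceptional groups, should any exist. What remains of it is the following:

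\begin{question}
Is there an exceptional amenable group? If so, does it have a F\o lner sequence which satisfies (\ref{eq:growth}) and is good for $L^1$?
\end{question}

\section{Proof of Theorem \ref{thm:lamp}(ii)}

Write $\A_n=\A_{B_n^1}$. We first violate the weak type inequality in finite systems, and then take a product.

\begin{lem}\label{lem:bad}
For every integer $K\ge4$ there are a m.p.s.\ of $\mathbb{L}$ and a function $f_K\ge0$ with
\[
\mu\Big(\sup_n\A_nf_K>1\Big)\ge\frac K{32}\|f_K\|_1>0.
\]
\end{lem}

\begin{proof}
Let $N=2^{K+4}$ and give $X=\{0,1\}^{\Z/N\Z}\times\Z/N\Z$ the uniform measure. Let $\mathbb{L}$ act by
\[
\tau(\eta,y)=(\eta,y+1),\qquad\sigma_i(\eta,y)=(\eta+\one_{\{y-i\}},y),
\]
where configurations are added mod $2$. All the sites used below lie in $[-2K,2^{K+3}]$, so they are distinct mod $N$. Put
\[
Z=\{-2K,\dots,-1\}\cup\{2,4,8,\dots,2^{K+2}\},
\]
and let $f$ be the indicator of $\{(\eta,y):y=0,\ \eta|_Z=0\}$. Then $\|f\|_1=2^{-|Z|}/N$.

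Take integers $k,y$ with $K/2\le k\le K$ and $2^k\le y<2^{k+1}$. Set $r=2(K-k)$, so that $r\le K\le 2^k$, and set $n=y+r$. As $g$ ranges over $B_n^1$, the point $g(\eta,y)$ is uniformly distributed among the pairs $(\eta',y')$ such that $\eta'=\eta$ outside
\[
I=[y-n,y+n]=[-r,2y+r]
\]
and $y'\in I$. We have $0\in I$, $|I|<2^{k+3}$ and $2^{k+1}\le2y+r<2^{k+3}$. Therefore $z=|Z\cap I|$ equals $r+k+1$ or $r+k+2$. If $\eta$ vanishes on $Z\setminus I$, then
\[
\A_nf(\eta,y)=\frac{2^{-z}}{|I|}>2^{-r-2k-5}=2^{-2K-5}.
\]
The proportion of such $\eta$ is $2^{z-|Z|}\ge2^{2K-k+1-|Z|}$. For each $k$ there are $2^k$ values of $y$, and there are at least $K/2$ values of $k$. Hence
\[
\mu\Big(\sup_n\A_nf>2^{-2K-5}\Big)\ge\frac K2\cdot\frac{2^{2K+1-|Z|}}N=K2^{2K}\|f\|_1,
\]
and $f_K=2^{2K+5}f$ is as required.
\end{proof}

For $i\ge1$ apply the lemma with $K=4^i$, and let $m_i=\mu(\sup_n\A_nf_{4^i}>1)$. Take $\lceil1/m_i\rceil$ copies of this system, each equipped with the function $if_{4^i}$. Let $\mathbb{L}$ act diagonally on the product of all the copies, for all $i$, and let $f$ be the sum of their functions. Then
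\[
\|f\|_1\le\sum_i\frac2{m_i}\cdot i\cdot\frac{32m_i}{4^i}<\infty.
\]
To a copy with index $i$ attach the event $\{\sup_n\A_n(if_{4^i})>i\}$. These events are independent, and the sum of their probabilities diverges. By the Borel--Cantelli lemma, a.e.\ point lies in infinitely many of them. Since each $i$ has finitely many copies, $\sup_n\A_nf=\infty$ a.e.\hfill$\square$

\section{Proof of Theorem \ref{thm:main}}

Most of the work takes place on the group. Below, $\varphi:G\to[0,\infty)$ is a finitely supported function, and
\[
\varphi(V)=\sum_{g\in V}\varphi(g),\qquad\|\varphi\|=\varphi(G),\qquad\A_F\varphi(c)=\frac{\varphi(Fc)}{|F|}.
\]
We say that a product $TS$ of finite sets is \textit{direct} if $|TS|=|T||S|$. In that case $\A_{TS}\varphi=\A_S(\A_T\varphi)$.

For finite $K,V\subset G$ with $1\in K$, let $\partial_KV$ be the set of $c\in G$ such that $Kc$ meets both $V$ and its complement. Then
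\begin{equation}\label{eq:bd}
\partial_K(Vc)=(\partial_KV)c,\quad\partial_K(V\cup V')\subset\partial_KV\cup\partial_KV',\quad K^{-1}V\subset V\cup\partial_KV,
\end{equation}
and $|\partial_KV|/|V|\to0$ along any left F\o lner sequence.

The letter $\Phi$ stands for one of the functions $\Phi_0(t)=t$ and $\Phi_1(t)=t\log(e+t)$. Both are convex and increasing, and satisfy $t\le\Phi(t)\le t+t^2$ and $\Phi(2t)\le4\Phi(t)$.

\begin{defn}
A \textit{block} is a finite list $\B$ of finite nonempty subsets of $G$. It is \textit{$(\Phi,M)$-bounded} if for every $\varphi$
\[
\Big|\Big\{c\in G:\max_{F\in\B}\A_F\varphi(c)\ge1\Big\}\Big|\le M\sum_{g\in G}\Phi(\varphi(g)).
\]
Given blocks $\B_1,\B_2,\dots$, we write $r_k$ for the number of sets in $\B_k$, and $K_k$ for the union of these sets and $\{1\}$.
\end{defn}

The next lemma is a weighted form of the greedy disjointification of Ornstein and Weiss \cite{OW}, which is the case $\rho\equiv1$. The \textit{total size} of a family of sets is the sum of their cardinalities.

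\begin{lem}\label{lem:greedy}
Let $\rho:G\to[0,\infty)$ and $0<\lambda'<\lambda$. Let $\mathcal{E}$ be a finite family of finite sets with $\rho(E)\ge\lambda|E|$ for all $E\in\mathcal{E}$. Then $\mathcal{E}$ has a subfamily whose union $V$ and total size $v$ satisfy:
\begin{enumerate}
\item $\rho(V)\ge\lambda'v$;
\item $\rho(E\cap V)\ge(\lambda-\lambda')|E|$ for every $E\in\mathcal{E}$.
\end{enumerate}
\end{lem}

\begin{proof}
Go through $\mathcal{E}$ in any order. Select $E$ if the part of $E$ not covered by previously selected sets has weight at least $\lambda'|E|$. These parts are disjoint, which gives (i). Property (ii) is clear for a selected set. For a rejected set, it follows from the reason for its rejection.
\end{proof}

\begin{prop}\label{prop:max}
Let $\B_1,\dots,\B_m$ be $(\Phi,M)$-bounded blocks, and suppose that
\[
\Big|\bigcup_{k<l}K_k^{-1}F\Big|\le M'|F|\quad\text{for all }l\text{ and all }F\in\B_l.
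\]
Then their concatenation is $(\Phi,4(M+M'))$-bounded.
\end{prop}

\begin{proof}
Let $C$ be the finite set of points at which some average $\A_F\varphi$, with $F$ in one of the blocks, is at least $2$. It suffices to show that $|C|\le(M+M')\sum_g\Phi(\varphi(g))$, since this can then be applied to $2\varphi$. For each $c\in C$ fix $l(c)$ and $F(c)\in\B_{l(c)}$ with $\A_{F(c)}\varphi(c)\ge2$.

We define sets $V_l$ and $N_l=\bigcup_{k<l}K_k^{-1}V_l$ for $l=m,m-1,\dots,1$. At step $l$ put
\[
C_l=\{c\in C:l(c)=l\}\setminus\bigcup_{l'>l}N_{l'}.
\]
Apply Lemma \ref{lem:greedy} to the sets $F(c)c$, $c\in C_l$, with $(\rho,\lambda,\lambda')=(\varphi,2,1)$. Let $V_l$ and $v_l$ be the resulting union and total size.

If $l'>l$ and $F(c)c$ meets $V_{l'}$, where $l(c)=l$, then $c\in N_{l'}$. So the sets $V_l$ are pairwise disjoint. By part (i) of the lemma,
\[
|N_l|\le M'v_l\le M'\varphi(V_l)\le M'\sum_{g\in V_l}\Phi(\varphi(g)).
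\]
By part (ii), $\A_{F(c)}(\varphi\one_{V_l})(c)\ge1$ for every $c\in C_l$. As $\B_l$ is $(\Phi,M)$-bounded,
\[
|C_l|\le M\sum_{g\in V_l}\Phi(\varphi(g)).
\]
Finally $C\subset\bigcup_l(C_l\cup N_l)$, and we sum over $l$.
\end{proof}

Blocks consisting of one set are $(\Phi_0,1)$-bounded, and for them the proposition is the maximal inequality behind Theorem \ref{thm:lin}. Our blocks will be built from the following lists.

\begin{defn}
A list $S_0\subset S_1\subset\dots\subset S_J$ is a \textit{ladder} if either all the $S_j$ are finite subgroups of $G$, or $S_j=\{u^i:0\le i<2^j\}$ for an element $u$ of order at least $2^J$ (possibly infinite).
\end{defn}

\begin{lem}\label{lem:ladder}
Let $(S_j)$ be a ladder, let $\lambda>0$, and let $P$ be the union of finitely many sets of the form $S_jc$.
\begin{enumerate}
\item If the average of $\varphi$ on each of these sets is at least $\lambda$, then $|P|\le2\varphi(P)/\lambda$. In particular, a ladder is $(\Phi_0,2)$-bounded.
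\item If the average of $\varphi$ on each of these sets is at most $\lambda$, then $\varphi(P)\le2\lambda|P|$.
\item For $0<\alpha<\beta$, the numbers of upcrossings of the sequences $(\A_{S_j}\varphi(c))_j$, summed over $c\in G$, total at most $\|\varphi\|/(\beta-\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
The sets $S_jc$ are either cosets, any two of which are nested or disjoint, or segments of orbits of the permutation $c\mapsto uc$. In both cases a minimal subfamily with union $P$ covers no point more than twice. Summing over this subfamily gives (i) and (ii). For the boundedness in (i), note that $c\in S_jc$.

For subgroups, the averages form a reversed martingale on each coset $S_Jc$, and (iii) is Doob's crossing inequality. In the other case we use Bishop's inequality \cite{Bis}: for a probability preserving transformation and an integrable $\psi$, the expected number of upcrossings of the ergodic averages of $\psi$ is at most $\int(\psi-\alpha)^+/(\beta-\alpha)$. Apply it on each orbit of $c\mapsto uc$. An infinite orbit can first be closed up into a long cycle, because $\varphi$ has finite support and the segments have bounded length.
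\end{proof}

We come to the effective Vitali argument for blocks. Covers of high and of low average are placed alternately inside one another. Their volumes decay geometrically, and together they pay for all the upcrossings.

\begin{prop}\label{prop:up}
Let $\B_1,\dots,\B_m$ be blocks. Suppose that $\B_k$ consists of direct products $T_kS_{k,j}$, listed by increasing $j$, where the $S_{k,j}$ are terms of a ladder. Suppose also that
\begin{equation}\label{eq:inv}
\sum_{k<l}r_k|\partial_{K_k}F|\le|F|\quad\text{for all }l\text{ and all }F\in\B_l.
\end{equation}
Let $0<\alpha<\beta$, and let $U(c)$ be the number of upcrossings of $\A_F\varphi(c)$ as $F$ runs through $\B_1,\dots,\B_m$ in order. Then $\sum_cU(c)\le\kappa_0\|\varphi\|$, where $\kappa_0$ depends only on $\alpha$ and $\beta$.
\end{prop}

\begin{proof}
Put
\[
\gamma=(\beta/\alpha)^{1/3},\qquad\epsilon=1-\gamma^{-1},\qquad Q=\frac{\|\varphi\|}{\alpha\epsilon}.
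\]

\textbf{(a) The selection.} We work in stages $k=m,m-1,\dots,1$. At stage $k$ we select finitely many sets $Fc$ with $F\in\B_k$, and call their union $V_k$. For $0\le k\le m$ let
\[
d_k=\sum_{l>k}\one_{V_l}.
\]
Say that $c$ is \textit{clear at $k$} if $c\notin\partial_{K_k}E$ for every set $E$ selected at a stage $l>k$. In that case $d_k$ is constant on $K_kc$.

For $d\ge1$, let $C_{k,d}$ be the set of points $c$ which are clear at $k$, have $d_k(c)=d-1$, and for which some $F\in\B_k$ satisfies
\[
\A_F\varphi(c)\ge\beta\quad\text{if $d$ is odd},\qquad\A_F\varphi(c)\le\alpha\quad\text{if $d$ is even}.
\]
Let $F(c)$ be the last such $F$. The set $C_{k,d}$ is finite. For odd $d$ this is because $\varphi$ has finite support, and for even $d$ because $d_k$ does.

Apply Lemma \ref{lem:greedy} to the sets $F(c)c$, $c\in C_{k,d}$, with
\[
(\rho,\lambda,\lambda')=\begin{cases}(\varphi,\ \beta,\ \beta/\gamma)&d\text{ odd},\\(1,\ 1,\ 1/\gamma)&d\text{ even}.\end{cases}
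\]
The subfamilies so obtained, for all $d$, are the sets selected at stage $k$. Denote their unions by $V_{k,d}$ and their total sizes by $v_{k,d}$. Since the centres are clear, $V_{k,d}=V_k\cap\{d_k=d-1\}$. Consequently
\[
V^d:=\{d_0\ge d\}=\bigsqcup_kV_{k,d},\qquad V^1\supset V^2\supset\cdots.
\]

\textbf{(b) Geometric decay.} Let $v^d=\sum_kv_{k,d}$, and let $d$ be odd. Lemma \ref{lem:greedy}(i) gives $v^d\le\gamma\varphi(V^d)/\beta$, and also
\[
v^{d+1}\le\gamma|V^{d+1}|\le\gamma|V^d|\le\gamma v^d\le\gamma^2\varphi(V^d)/\beta.
\]
The sets making up $V^{d+1}$ have average at most $\alpha$, so
\[
\varphi(V^{d+2})\le\varphi(V^{d+1})\le\alpha v^{d+1}\le\varphi(V^d)/\gamma.
\]
Thus $\sum_{d\text{ odd}}\varphi(V^d)\le\|\varphi\|/\epsilon$. Since $\gamma^2/\beta\le1/\alpha$, we get
\begin{equation}\label{eq:vol}
\sum_{d\text{ odd}}\frac{\varphi(V^d)}\beta\le Q,\qquad\sum_d|V^d|\le\sum_dv^d\le2Q.
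\end{equation}

\textbf{(c) Upcrossings inside a block.} Let $U_k(c)$ be the number of upcrossings of $(\A_F\varphi(c))_{F\in\B_k}$. Fix $k$ and $d$. For $c\in C_{k,d}$ write $F(c)=T_kS_{k,j(c)}$, and put
\[
P_{k,d}=\bigcup_{c\in C_{k,d}}S_{k,j(c)}c\ \supset\ C_{k,d}.
\]
By Lemma \ref{lem:greedy}(ii), the function $\A_{T_k}(\rho\one_{V_{k,d}})$ has average at least $\lambda-\lambda'=\epsilon\lambda$ on each set in this union. Its total mass is $\rho(V_{k,d})$. So Lemma \ref{lem:ladder}(i) gives $|P_{k,d}|\le2\rho(V_{k,d})/(\epsilon\lambda)$, and by (\ref{eq:vol})
\begin{equation}\label{eq:P}
\sum_{k,d}|P_{k,d}|\le6Q/\epsilon.
\end{equation}

Let $\chi=\A_{T_k}\varphi$, so that the averages in $\B_k$ are the numbers $\A_{S_{k,j}}\chi(c)$. For each $c\in C_{k,d}$ with $U_k(c)\ge1$, fix a pattern of length $U_k(c)$ in $\B_k$, and let $i(c)$ be its last low index. Since $F(c)$ was the last high set or the last low set, $i(c)\le j(c)$. Hence the union $Y$ of the sets $S_{k,i(c)}c$ is contained in $P_{k,d}$. By Lemma \ref{lem:ladder}(ii), $\chi(Y)\le2\alpha|P_{k,d}|$.

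The first $U_k(c)-1$ pairs of the pattern involve only subsets of $S_{k,i(c)}c$. They therefore form a pattern for $\chi\one_Y$ as well. By Lemma \ref{lem:ladder}(iii),
\begin{equation}\label{eq:inside}
\sum_{c\in C_{k,d}}(U_k(c)+2)\le3|C_{k,d}|+\frac{\chi(Y)}{\beta-\alpha}\le\frac{3\beta}{\beta-\alpha}|P_{k,d}|.
\end{equation}

\textbf{(d) Counting all upcrossings.} Let $C_k=\bigcup_dC_{k,d}$. We claim that for every $c$
\begin{equation}\label{eq:count}
U(c)\le d_0(c)+\sum_{k:\,c\in C_k}(U_k(c)+2)+3\sum_{k:\,c\text{ not clear at }k}r_k.
\end{equation}
Take a pattern of length $U(c)$. At most $U_k(c)\le r_k$ of its pairs lie entirely in $\B_k$. If there is such a pair, then $\B_k$ contains both a low and a high set for $c$, so $c\in C_k$ or $c$ is not clear at $k$.

Now consider a pair with low end in $\B_k$ and high end in $\B_l$, where $l>k$. The intervals $(k,l]$ belonging to different pairs are disjoint. Hence at most $d_0(c)$ of these pairs have $d_k(c)\ne d_l(c)$. Suppose that $d_k(c)=d_l(c)$.
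\begin{itemize}
\item If this value is even, then $c\in C_l$ or $c$ is not clear at $l$. Charge the pair to $l$.
\item If it is odd, then $c\in C_k$ or $c$ is not clear at $k$. Charge the pair to $k$.
\end{itemize}
An index is charged at most once as a low end and at most once as a high end. This proves (\ref{eq:count}).

Sum (\ref{eq:count}) over $c$. The first term contributes $\sum_d|V^d|\le2Q$. The second is bounded by (\ref{eq:inside}) and (\ref{eq:P}). By (\ref{eq:bd}) and (\ref{eq:inv}), the third contributes at most
\[
3\sum_l\ \sum_{E\text{ selected at stage }l}\ \sum_{k<l}r_k|\partial_{K_k}E|\le3\sum_dv^d\le6Q.
\]
Altogether, $\sum_cU(c)\le\big(8+\frac{18\beta}{\epsilon(\beta-\alpha)}\big)Q$.
\end{proof}

Next we show that blocks of any length exist above any given set. In the exceptional case we use Rota's device \cite{Rota} of dominating symmetric products by a reversed martingale. This is where the logarithm is lost.

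\begin{lem}\label{lem:exist}
There is an integer $p\ge2$, depending only on $G$, with the following property. For every finite nonempty $T\subset G$ and every $J$, there is a list $(S_j)_{j=0}^J$ such that $|S_j|=p^j$, each product $TS_j$ is direct, and:
\begin{enumerate}
\item if $G$ is not exceptional, $(S_j)$ is a ladder;
\item if $G$ is exceptional, $(S_j)$ is $(\Phi_1,64)$-bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=T^{-1}T$. The product $TS$ is direct if $SS^{-1}\cap D=\{1\}$.

\textbf{I. $G$ does not have bounded exponent.} Take a cyclic subgroup with more than $4^J|D|$ elements. In a cyclic group an equation $u^i=a$ has at most $i$ solutions. So there is $u$ with $u^i\notin D$ for all $1\le i<2^J$. The ladder defined by $u$ works, with $p=2$.

\textbf{II. $G$ has bounded exponent and is not exceptional.} Then $G$ has arbitrarily large finite subgroups, and only finitely many primes divide their orders. By Sylow's theorem, for some prime $p$ it has arbitrarily large finite $p$-subgroups. A maximal abelian normal subgroup $A$ of a finite $p$-group is its own centralizer, so the order of the $p$-group is at most $|A|!$. Thus $G$ has arbitrarily large abelian $p$-subgroups. As the exponent is bounded, it contains $(\Z/p\Z)^r$ for every $r$.

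Fix such a subgroup $E$ with $|E|>p^J|D|$, and put $S_0=\{1\}$. Suppose that $j<J$ and that $S_j\le E$ has order $p^j$ and satisfies $S_j\cap D=\{1\}$. For $1\le i<p$ the map $u\mapsto u^i$ permutes $E$. So at most $(p-1)p^j|D|<|E|$ elements $u\in E$ have $u^i\in DS_j$ for some such $i$. For any other $u$, the subgroup $S_{j+1}=\langle S_j,u\rangle$ has order $p^{j+1}$ and meets $D$ only in $1$.

\textbf{III. $G$ is exceptional.} Let $\Delta$ be the normal subgroup of elements with finite conjugacy class. By Dietzmann's lemma \cite[Section 14.5]{Rob}, a finite conjugation invariant set of torsion elements generates a finite group. So $\Delta$ is locally finite, and therefore finite.

We choose $u_1,\dots,u_{J+1}$ inductively, and set $W_0=\{1\}$ and $W_j=W_{j-1}\cup W_{j-1}u_j$. We maintain that $|W_j|=2^j$, that $TW_j$ is direct, and that $W_j^{-1}W_j\cap\Delta=\{1\}$. Given $W=W_{j-1}$, these properties pass to $W_j$ provided that
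\[
TWu_j\cap TW=\emptyset\quad\text{and}\quad u_j\notin W^{-1}W\Delta.
\]
This excludes finitely many elements. We also require that
\begin{equation}\label{eq:conj}
u_j^{-1}au_j\ne a'\quad\text{for all }a\in(TW)^{-1}TW\text{ and }a'\in W^{-1}W\setminus\{1\}.
\end{equation}
Each pair $(a,a')$ excludes at most one coset of the centralizer of $a'$, which has infinite index because $a'\notin\Delta$. By Neumann's lemma \cite{Neu}, a group is not a finite union of cosets of subgroups of infinite index. So a suitable $u_j$ exists.

Put $S_{j-1}=W_{j-1}u_jW_{j-1}^{-1}$. Suppose that $twu_jw'^{-1}=t_1w_1u_jw_1'^{-1}$, with $t,t_1\in T$ and $w,w',w_1,w_1'\in W_{j-1}$. Then
\[
u_j^{-1}(t_1w_1)^{-1}(tw)u_j=w_1'^{-1}w'.
\]
By (\ref{eq:conj}), $w'=w_1'$. Hence $tw=t_1w_1$, and so $t=t_1$ and $w=w_1$. Thus $|S_j|=4^j$ and $TS_j$ is direct, and we take $p=4$.

It remains to prove boundedness. On $G\times\{0,1\}^{J+1}$ let $\nu$ be the product of counting measure and the uniform probability. Put
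\[
X_j(c,\omega)=(u_1^{\omega_1}\cdots u_j^{\omega_j})^{-1}c.
\]
The partitions defined by $(X_j,\omega_{j+1},\dots,\omega_{J+1})$ have finite atoms and become coarser as $j$ grows. The conditional expectation of $(c,\omega)\mapsto\varphi(c)$ on the $j$-th partition is $\psi_j=(\A_{W_j}\varphi)(X_j)$. Let $\psi^*=\max_j\psi_j$. Doob's maximal inequality, applied to $\varphi\one_{\{\varphi>\lambda/2\}}$, gives
\[
\nu(\psi^*>\lambda)\le\frac2\lambda\sum_{g:\,\varphi(g)>\lambda/2}\varphi(g).
\]
For fixed $c$ and $1\le j\le J+1$,
\[
\mathbb{E}_\omega\psi_j(c,\omega)=4^{-j}\sum_{w,w'\in W_j}\varphi(ww'^{-1}c)\ge\frac14\A_{S_{j-1}}\varphi(c),
\]
as one sees by keeping the terms with $w\in W_{j-1}u_j$ and $w'\in W_{j-1}$. So if $\max_j\A_{S_j}\varphi(c)\ge1$, then $\mathbb{E}_\omega(\psi^*-\frac18)^+\ge\frac18$. The number of such $c$ is therefore at most
\[
8\int_{1/8}^\infty\nu(\psi^*>\lambda)\,d\lambda\le16\sum_g\varphi(g)\log^+(16\varphi(g))\le64\sum_g\Phi_1(\varphi(g)).\qedhere
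\]
\end{proof}

The passage from the group to a m.p.s.\ is standard. We include the short proof.

\begin{lem}\label{lem:transfer}
Let $(F_n)$ be a left F\o lner sequence.
\begin{enumerate}
\item If every finite initial part of $(F_n)$ is $(\Phi,M)$-bounded, then in every m.p.s.
\begin{equation}\label{eq:weak}
\mu\Big(\sup_n\A_{F_n}f>1\Big)\le M\int\Phi(f)\,d\mu\quad(\forall f\ge0).
\end{equation}
Likewise, if $\sum_cU(c)\le\kappa\|\varphi\|$ for every $\varphi$ and every finite initial part, then $\int U\,d\mu\le\kappa\|f\|_1$ for all integrable $f\ge0$.
\item If (\ref{eq:weak}) holds, then $\A_{F_n}f\to\mathbb{E}(f|\mathscr{I})$ a.e.\ whenever $\Phi(|f|)$ is integrable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $K=F_1\cup\dots\cup F_m$, let $\delta>0$, and take a finite $\Omega\subset G$ with $|K\Omega|\le(1+\delta)|\Omega|$. Put $\varphi_x(g)=f(gx)\one_{K\Omega}(g)$. Then $\A_{F_n}\varphi_x(c)=\A_{F_n}f(cx)$ for $c\in\Omega$ and $n\le m$. Apply the hypothesis to $\varphi_x$, integrate over $x$ and divide by $|\Omega|$. Then let $\delta\to0$ and $m\to\infty$.

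(ii) Consider the span of the bounded invariant functions and the functions $x\mapsto h(x)-h(gx)$, with $h$ bounded and $g\in G$. This span is dense in $L^2$, and convergence holds on it by the F\o lner property. Given $\delta>0$, truncation and $L^2$ approximation give $f'$ in the span such that $f''=|f-f'|$ satisfies $\int\Phi(f''/\delta)\,d\mu<\delta$. Then
\[
\limsup_n|\A_{F_n}f-\mathbb{E}(f|\mathscr{I})|\le\sup_n\A_{F_n}f''+\mathbb{E}(f''|\mathscr{I})\quad\text{a.e.}
\]
The right side exceeds $2\delta$ on a set of measure at most $(M+1)\delta$. Let $\delta\to0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}:} Take $(\Phi,M)=(\Phi_1,64)$ if $G$ is exceptional, and $(\Phi,M)=(\Phi_0,2)$ otherwise. Let $p$ be given by Lemma \ref{lem:exist}.

\textbf{The sequence.} We choose a subsequence $(T_k)$ of a left F\o lner sequence, together with blocks $\B_k$. Let $T_1$ be the first term. Suppose that $T_1,\dots,T_k$ and $\B_1,\dots,\B_{k-1}$ have been chosen. Take $T_{k+1}$ so far along the sequence that $|T_{k+1}|\ge|T_k|$ and
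\[
\sum_{i\le k-1}r_i|\partial_{K_i}T_{k+1}|\le|T_{k+1}|.
\]
Let $J_k$ be the largest integer with $p^{J_k+1}|T_k|\le p^{k+1}|T_{k+1}|$, and note that $J_k\ge k$. Apply Lemma \ref{lem:exist} to $T_k$ and $J_k$ to get sets $S_{k,j}$, and put
\[
\B_k=(T_kS_{k,j})_{j=k}^{J_k}.
\]
Let $(F_n)$ be the concatenation of $\B_1,\B_2,\dots$.

Consecutive cardinalities have ratio $p$ inside a block, and ratio in $[p,p^2)$ from one block to the next. So (\ref{eq:growth}) holds with $b=p^2$. Each $F\in\B_l$ is a disjoint union of at least $p^l$ right translates of $T_l$. Hence $(F_n)$ is a left F\o lner sequence, and by (\ref{eq:bd})
\begin{equation}\label{eq:gap}
\sum_{k\le l-2}r_k|\partial_{K_k}F|\le|F|\quad\text{for all }F\in\B_l.
\end{equation}
No invariance is imposed between adjacent blocks. This is what allows $\B_k$ to grow until it reaches the size of $\B_{k+1}$.

\textbf{Convergence.} We have $\A_{T_kS_{k,j}}\varphi=\A_{S_{k,j}}(\A_{T_k}\varphi)$, and convexity gives $\sum_g\Phi(\A_{T_k}\varphi(g))\le\sum_g\Phi(\varphi(g))$. So each $\B_k$ is $(\Phi,M)$-bounded. By (\ref{eq:bd}) and (\ref{eq:gap}), Proposition \ref{prop:max} applies with $M'=2$ to the blocks of even index, and separately to those of odd index. Thus every finite initial part of $(F_n)$ is $(\Phi,8(M+2))$-bounded. Lemma \ref{lem:transfer} now gives (\ref{eq:weak}), with constant $8(M+2)$, and the convergence assertions.

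\textbf{Upcrossings.} Let $G$ be non-exceptional. Fix $\varphi$ and $m$, and let $U(c)$ count the upcrossings along $\B_1,\dots,\B_m$. Call a pair \textit{adjacent} if its low end lies in some $\B_k$ and its high end lies in $\B_{k+1}$.

Suppose that a pattern of length $U(c)$ has $q$ adjacent pairs. Deleting them leaves a pattern of length $U(c)-q$. Alternatively, we can match the low end of the first adjacent pair with the high end of the second, the low end of the third with the high end of the fourth, and so on. This gives a pattern of length $\lfloor q/2\rfloor$. Neither new pattern has adjacent pairs, and one of them has length at least $(U(c)-1)/3$.

Let $\xi_1,\dots,\xi_{m+1}$ be independent fair bits, and let
\[
\Lambda=\{k\le m:\xi_k=1,\ \xi_{k+1}=0\}.
\]
Let $U^\Lambda(c)$ count the upcrossings along the blocks indexed by $\Lambda$. A non-adjacent pair has both ends in these blocks with probability at least $1/16$. Hence $U(c)-1\le48\,\mathbb{E}U^\Lambda(c)$.

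The set $\Lambda$ contains no two consecutive integers. So by (\ref{eq:gap}), Proposition \ref{prop:up} applies to the blocks it indexes. Also, $U(c)\ge1$ for at most $32\|\varphi\|/\beta$ points $c$, by the maximal inequality just proved. Therefore
\[
\sum_cU(c)\le(48\kappa_0+32/\beta)\|\varphi\|,
\]
and Lemma \ref{lem:transfer}(i) completes the proof.\hfill$\square$

\section{Proofs of Corollary \ref{cor:enum} and Theorem \ref{thm:lamp}(i)}

\noindent\textbf{Proof of Corollary \ref{cor:enum}:} Let $(F_n)$ and $\Phi$ be as in the preceding proof. If $F_n$ belongs to $\B_k$, write $T(n)=T_k$, and call the disjoint right translates of $T(n)$ that make up $F_n$ its \textit{tiles}. The sequence $(T(n))$ is left F\o lner, and $|T(n)|/|F_n|\to0$.

Let $a_1,a_2,\dots$ be any enumeration of $G$. List the elements of $F_1$ tile by tile, then $a_1$, then the elements of $F_2$ tile by tile, then $a_2$, and so on. Keep only the first occurrence of each element. This gives an enumeration $g_1,g_2,\dots$ of $G$. Let $E_N=\{g_1,\dots,g_N\}$.

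For all large $N$ there is $n=n(N)\ge2$, tending to infinity with $N$, such that $E_N$ is the union of:
\begin{itemize}
\item the sets $F_1,\dots,F_{n-1}$ and some of the tiles of $F_n$;
\item a subset of one further tile of $F_n$, and a subset of $\{a_1,\dots,a_n\}$.
\end{itemize}
In particular $N\ge|F_n|/b$. Fix $g\in G$ and put $\delta_i=|gT(i)\setminus T(i)|/|T(i)|$. Since $\delta_i\to0$ and $|F_i|\le2^{i-n}|F_n|$ for $i\le n$,
\[
|gE_N\setminus E_N|\le\sum_{i\le n}\delta_i|F_i|+|T(n)|+n=o(|F_n|).
\]
So $(E_N)$ is a left F\o lner sequence. For $f\ge0$ and these $N$,
\begin{align*}
\A_{E_N}f(x)&\le\frac b{|F_n|}\sum_{i\le n}\big(|F_i|\A_{F_i}f(x)+f(a_ix)\big)\\
&\le2b\sup_i\A_{F_i}f(x)+b\sum_{i\ge1}\frac{f(a_ix)}{|F_i|}.
\end{align*}
The last series has integral at most $2\|f\|_1$. Hence a tail of $(E_N)$ satisfies (\ref{eq:weak}), with the same $\Phi$ and a larger constant, and Lemma \ref{lem:transfer}(ii) applies.\hfill$\square$

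\medskip
\noindent\textbf{Proof of Theorem \ref{thm:lamp}(i):} Write $B_n=B_n^\theta$. This is the direct product $I_nH_n$, where $I_n=\{\tau^i:|i|\le\theta n\}$. Fix an integer $R\ge2/(1-\theta)$, and for $k\ge1$ let
\[
\B_k=(B_n)_{R^{k-1}\le n<R^k}.
\]
For $n$ in this range, $I_n\subset I_{R^k}$ and $|I_{R^k}|\le2R|I_n|$. Therefore
\[
\A_{B_n}\varphi\le2R\,\A_{H_n}(\A_{I_{R^k}}\varphi).
\]
The subgroups $H_n$ in this range form a ladder, so $\B_k$ is $(\Phi_0,4R)$-bounded.

Let $B_n$ belong to $\B_l$, with $l\ge3$, and put $m=R^{l-2}$. Then $K_k\subset B_m$ for all $k\le l-2$, and $2m\le(1-\theta)n$. An element of $B_m^{-1}B_n$ has the form
\[
h'\tau^ih=\tau^i(\tau^{-i}h'\tau^i)h,\qquad h'\in H_m,\quad h\in H_n,\quad|i|\le\lfloor\theta n\rfloor+\lfloor\theta m\rfloor.
\]
Since $m+|i|\le2m+\theta n\le n$, the element $\tau^{-i}h'\tau^i$ lies in $H_n$. Also $|i|\le2\lfloor\theta n\rfloor$. Thus $|B_m^{-1}B_n|\le2|B_n|$.

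Proposition \ref{prop:max} now applies with $M'=2$ to the blocks of even index, and separately to those of odd index. By Lemma \ref{lem:transfer}, $(B_n)$ is good for $L^1$.\hfill$\square$

\end{document}
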